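\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,times}
\usepackage[noend]{algorithmic}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\noindent{\bf Proof:}}{\hspace*{\fill}\rule{6pt}{6pt}\bigskip}
\newcommand{\E}{\mathop{\bf E}\nolimits}
\newcommand{\pop}{\mathrm{pop}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\ex}{\mathrm{ex}}

\begin{document}

\title{Unconditionally Private Access of Outsourced Data \\
via Three-Server Oblivious RAM Simulation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Alice wants to keep $n$ words of data with three storage providers who do not
collude. None of them should learn anything about her data or about which words
she uses, no matter how much computing power they have.
The best known solutions to this information-theoretic version of
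\emph{oblivious RAM simulation} move $\log^{2-o(1)} n$ words per access, whereas
the known lower bound is $\Omega(\log n)$.
We close this gap up to a factor of $\log\log n$, by giving a simulation with
amortized overhead $O(\log n\log\log n)$ and negligible error.
For blocks of $\Omega(\log n\log\log n)$ bits the overhead is $O(\log n)$,
which is optimal.
The servers only store words, and we use no encryption, pseudorandom function,
or random oracle. The main ingredient is a hierarchy of read-once tables that
serves as its own position map.
\end{abstract}

\section{Introduction}

Suppose Alice has more data than she can store, and she rents space from three
providers, Bob, Carol, and Dave. Each of them follows her instructions and keeps
what he or she sees from the other two. Each may also record everything and
analyze it decades later, so Alice does not want her privacy to rest on any
computational assumption.

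Hiding the contents of her memory is easy, since she can split every word into
two random shares. Hiding \emph{which} words she uses is the oblivious RAM
simulation problem of Goldreich and Ostrovsky~\cite{go}. Its cost is measured by
the \emph{overhead}, the number of server accesses that Alice makes for each
access of her own.

If Alice has a pseudorandom function, then the optimal overhead is
$\Theta(\log n)$, whether she uses one server or
several~\cite{optorama,ln,lsy,lo}. The function tells her for free where an item
has been hidden. Without it she must look this up in a \emph{position map},
which is itself too large for her to store. The usual remedy is to simulate the
position map recursively, at the cost of a second logarithmic factor. It has
been open whether several servers allow her to avoid this factor for words of
the standard size, $\Theta(\log n)$ bits.

\subsection{Our Results}
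We show that they do. With three servers, Alice can perform an oblivious RAM
simulation with amortized overhead $O(\log n\log\log n)$, using
$O(\log n\log\log n)$ words of private memory and $O(n\log\log n)$ words at the
servers. The distribution of each server's view is exactly independent of her
data and her requests. The simulation fails with probability
$n^{-\Omega(\log\log n)}$ per request.

We derive two consequences. For blocks of $B=\Omega(\log n\log\log n)$ bits, the
overhead is $O(\log n)$, which matches the lower bound of Larsen, Simkin, and
Yeo~\cite{lsy}. With only a constant number of private words, the overhead is
$\log n\cdot(\log\log n)^{O(1)}$. For word-sized blocks we fall short of the
lower bound by a factor of $\log\log n$. We have not tried to make the constants
small.

Our starting point is the simulation of Goodrich and Mitzenmacher~\cite{gm}. It
keeps a hierarchy of tables in which no lookup is ever repeated, it rebuilds
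each table in linear time, and it absorbs the rare overflows of all the tables
in one shared stash. Its linear-time rebuilding comes from a large private
memory, and its lookups come from a random oracle. We obtain the former from the
three servers. To replace the latter, we let each table hold the locations of
the entries of the next one. The shared stash then takes on a new job, which is
to make up for entries that have been requested too often.

\subsection{Previous Related Results}
Ajtai~\cite{ajtai} and Damg\aa{}rd {\it et al.}~\cite{dmn} give the first
single-server simulations that need no random functions. In this setting Path
ORAM~\cite{path} and its relatives~\cite{cs} reach overhead $O(\log^2 n)$ with
negligible error, and Chan {\it et al.}~\cite{csln} reach
$O(\log^3 n/\log\log n)$ with no error. Tree-based schemes have logarithmic
overhead once blocks have $\Omega(\log^2 n)$ bits, because the position map is
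then cheap by comparison.

Ostrovsky and Shoup~\cite{os} introduce simulations with several servers, and Lu
and Ostrovsky~\cite{lo} obtain overhead $O(\log n)$ with two servers and a
pseudorandom function. Two unconditional results are closest to ours. Chan,
Katz, Nayak, Polychroniadou, and Shi~\cite{cknps} achieve overhead $O(\log^2 n)$
with three servers and no error. Noble, Falk, and Ostrovsky~\cite{meta} let the
three servers compute, and they communicate
$O((B+\log^2 n)\log n/\log\log n)$ bits per access to a $B$-bit block. For
word-sized blocks this is an overhead of $O(\log^2 n/\log\log n)$, the best
previous bound of which we are aware. Our scheme communicates
$O(B\log n+\log^2 n\log\log n)$ bits, with no computation at the servers.

On the negative side, Larsen, Simkin, and Yeo~\cite{lsy} extend the bound of
Larsen and Nielsen~\cite{ln} to several servers that only store data. The
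overhead is $\Omega(\log n)$ even if just one server is observed, a small
constant error is allowed, and Alice has a polylogarithmic private memory.

We borrow several ideas besides those of~\cite{gm}. Sharing a stash among levels
is due to Goodrich {\it et al.}~\cite{gmot}, and feeding a stash back into the
hierarchy appears in~\cite{klo}. Using one level to guide the search in the next
is fractional cascading~\cite{cg}, and storing secret positions in parent nodes
is standard for oblivious data structures~\cite{ods}. Buckets that can be read a
bounded number of times appear in Ring ORAM~\cite{ring}. Our stash analysis
begins with the subtree argument used for Path ORAM~\cite{path}. The primitives
of Section~\ref{sec:prim} are known~\cite{cknps,hamada,lwz}, and we prove them
only for completeness.

\section{Preliminaries}

\subsection{The Three-Server Model}
Alice simulates an array of $n$ words, each of $\Theta(\log n)$ bits. A
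\emph{request} names an address, obtains its value, and optionally replaces it.
The sequence of requests is fixed in advance but is given to Alice one request
at a time. A \emph{probe} reads or writes one word at one server. The
\emph{view} of a server consists of the probes sent to it, with their addresses,
their contents, and their positions in the sequence of all of Alice's probes. A
simulation is \emph{oblivious} if the distribution of each server's view depends
only on $n$ and the number of requests. Alice can privately draw a uniform
integer from any range. Logarithms are to base 2, and $n$ is sufficiently large.

\subsection{Limited Independence}
A random function is \emph{$k$-wise independent} if its values on any $k$
distinct arguments are independent and uniform. A random polynomial of degree
less than $k$ over a field of order $2^{\lceil\log n\rceil}$, truncated to the
desired number of bits, has this property and occupies $O(k)$ words~\cite{wc}.
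The only hash functions that we use are of this kind, and the servers' views
will be independent of them.

\section{Oblivious Rearrangement with Three Servers}
\label{sec:prim}

It is convenient to describe our algorithms for a \emph{hidden memory}. This is
a single external memory whose contents cannot be observed. Besides reads and
writes, it supports an operation {\sc Shuffle}, which applies a fresh, secret,
uniformly random permutation to an array of $m$ entries of $b$ words each, at
cost $O(mb)$. The \emph{trace} of a program is the sequence of addresses that it
reads and writes, together with the arrays on which it calls {\sc Shuffle}.

\begin{lemma}
\label{lem:hidden}
A program for a hidden memory can be run on three servers with a constant-factor
increase in cost, so that each server's view can be generated from the trace
using independent random coins.
\end{lemma}
\begin{proof}
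To write a word $y$, Alice draws a fresh random word $R$ and gives $R$ to Bob
and $R\oplus y$ to Carol. To read it, she reads both shares. Every word sent to
a given server is uniform and independent of the rest of that server's view and
of the program's execution.

To shuffle, she makes three passes, one for each pair of servers. In a pass she
copies the array to that pair and runs the Fisher--Yates shuffle there, using
fresh shares for every write. Finally she copies the array back. Each pass makes
$O(mb)$ probes, on a schedule that depends only on $m$ and $b$. A server sees
the random swaps of two passes and nothing of the remaining one. That pass
applies a uniform permutation, so the composition of all three is uniform and
independent of the server's view.
\end{proof}

\begin{lemma}
\label{lem:prim}
Each of the following operations on arrays with $m$ entries of $b$ words in
total can be done in a hidden memory at cost $O(mb)$. The distribution of its
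trace depends only on the array sizes, even when we condition on its input and
output.
\begin{enumerate}
\item {\sc Draw}: produce an array holding a uniformly random permutation of
$1,\ldots,m$.
\item {\sc Permute}: given entries labeled by distinct destinations in
$1,\ldots,m$, move each to its destination.
\item {\sc Partition}: move the marked entries in front of the unmarked ones,
preserving the order within each class.
\item {\sc Merge}: stably merge two sorted arrays.
\end{enumerate}
\end{lemma}
\begin{proof}
For {\sc Draw}, write down $1,\ldots,m$ and shuffle. For {\sc Permute}, shuffle
the entries, and then scan them and write each to its destination in a new
array. The sequence of destinations is a uniform permutation, whatever the
input. For {\sc Partition}, count the marked entries in one scan, compute all
the destinations in a second scan, and permute.

For {\sc Merge}, append a sentinel $+\infty$ to each array and concatenate the
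two. Draw a permutation $\pi$ of $1,\ldots,m+2$. In one scan, give entry $i$ the
destination $\pi(i)$ and a link $\pi(i+1)$, and remember the destinations of the
two first entries. Permute, and read these two entries. Then repeat the
following $m$ times: output the smaller of the two entries in hand, preferring
the first array in a tie, and read its successor through its link. This reads
every entry once, in an order that is determined by the input. The addresses
read are the images of this order under $\pi$, so they are in uniformly random
order.
\end{proof}

Lists in the hidden memory are always padded to a publicly known length with
\emph{blanks}, which sort last. To delete entries from a list, we overwrite them
with blanks during a scan and then partition.

\section{Oblivious RAM Simulations}

We first give the idea. Alice hashes each address to a root-to-leaf path in a
binary tree. Recently used addresses are stored near the root, and they move
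toward the leaves as the levels of the tree are rebuilt. The path of an address
stays the same for a long time, so it must never be shown to a server. Each
level is therefore stored as a secretly permuted table that has several copies
of every node, and each copy lists the positions of all the copies of the node's
children. Alice reads one copy per level, and she never reads a copy twice.

Two difficulties arise. First, Alice must know which copy of a node is the next
unused one. She can work this out, because the addresses that used the earlier
copies are recent, and so she has already met them higher up on the same path.
Second, a node may run out of copies. The request that reads the last copy then
puts the node's contents in the stash, from where they move down the same path
in time to be met by later requests. With $\Theta(\log\log n)$ copies, this is
rare enough to fit in the space that the tree already has.

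We now give the details. Let
\[
\rho=\lceil\log\log n\rceil,\quad r=200\rho,\quad Z=2r,\quad
K=\lceil\log n\rceil,\quad S=Z(K+1).
\]
Let $L$ be the least integer with $\rho2^L\ge n$, and let
$\Lambda_\ell=\rho2^\ell$. Requests are grouped into \emph{epochs} of length
$\Lambda_L$ and are numbered $\tau=1,2,\ldots$ within each epoch. In each epoch,
Alice uses a fresh $rK$-wise independent function to give every address an
$L$-bit \emph{tag}. A tag names a root-to-leaf \emph{path} in the complete
binary tree with levels $0,\ldots,L$.

A \emph{fact} is one of the following:
\begin{itemize}
\item a \emph{record}, which consists of an address, its tag, a value, and the
time $\tau$ of the request that created it (0 at the start of an epoch);
\item a \emph{pointer}, which consists of a node, a copy number in
$1,\ldots,r$, and the position of that copy.
\end{itemize}
An \emph{item} is either a record or an \emph{echo}. An echo consists of a fact,
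a tag, and a level, called its \emph{origin}. Facts and items occupy $O(1)$
words. We order items by tag. Among items with the same tag, records come first,
ordered by address and then by time, and echoes are tied.

Each node has a \emph{bucket} with room for $Z$ items. Every item lies either in
a bucket on the path of its tag or in Alice's private \emph{stash}, which has
room for $S$ items. For each level $\ell$, the hidden memory holds three arrays.
\begin{itemize}
\item $B_\ell$ lists the buckets of the level from left to right, each in sorted
order and padded to $Z$ slots.
\item $P_\ell$ is a random permutation of $1,\ldots,r2^\ell+\Lambda_\ell$. Its
first $r2^\ell$ entries are indexed by the pairs $(v,i)$, for the nodes $v$ of
the level from left to right and $i=1,\ldots,r$. Its last $\Lambda_\ell$ entries
are the \emph{dummy positions}.
\item $H_\ell$ is a table of cells of $O(r)$ words each. For every $i$, cell
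$P_\ell[v,i]$ holds the \emph{page} of $v$. The page consists of the facts
carried by the items in the bucket of $v$ and, if $\ell<L$, the $2r$ pointers
$(u,j,P_{\ell+1}[u,j])$ for the children $u$ of $v$. The cells at dummy
positions are empty.
\end{itemize}
Alice keeps the $r$ pointers to the root in her private memory. Level $\ell$ is
rebuilt after every $\Lambda_\ell$ requests, and its arrays do not change in
between. We write $b_\ell$ for the time of its latest rebuild, so that
$b_0\ge b_1\ge\cdots\ge b_L=0$.

\paragraph{Access Phase.}
Figure~\ref{fig:access} shows how Alice serves request $\tau$, for an address
$x$ whose path is $v_0,\ldots,v_L$. She reads one dummy position and one cell at
every level, and all her other work is private. If the stash ever has to hold
more than $S$ items, she \emph{fails}.

\begin{figure}[t]
\begin{algorithmic}
\STATE Let $F$ consist of the root pointers and the facts carried by the stash.
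\STATE Set done $=$ {\bf false}.
\FOR{$\ell=0$ to $L$}
  \STATE Read dummy position number $\tau-b_\ell$ from $P_\ell$, and call it $p$.
  \STATE Let $A$ be the set of addresses whose paths contain $v_\ell$ and that
  have a record in $F$ with time greater than $b_\ell$.
  \IF{$x\in A$}
    \STATE Set done $=$ {\bf true}.
  \ENDIF
  \IF{done $=$ {\bf false} and $|A|<r$}
    \STATE Replace $p$ by the position of copy $|A|+1$ of $v_\ell$, as given by $F$.
  \ENDIF
  \STATE Read $H_\ell[p]$ and add its facts to $F$.
  \IF{done $=$ {\bf false} and $|A|=r-1$}
    \STATE For each fact just read, add to the stash an echo of it, with the tag
    of $x$ and origin $\ell$.
  \ENDIF
\ENDFOR
\STATE Return the value in the latest record for $x$ in $F$.
\STATE Add to the stash a record for $x$ with time $\tau$ and its new (or
unchanged) value.
\end{algorithmic}
\caption{\label{fig:access} Serving request $\tau$, for an address $x$ with path
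$v_0,\ldots,v_L$.}
\end{figure}

\paragraph{Rebuild Phase.}
After request $\tau$, if $\rho$ divides $\tau$, let $s\le L$ be the largest
level for which $\Lambda_s$ divides $\tau$. Alice rebuilds levels $0,\ldots,s$
as follows.
\begin{enumerate}
\item \emph{Gather.} She sorts the stash privately and writes it out as a list
$Q$ of length $S$. For $\ell=0,\ldots,s$, she moves the blanks of $B_\ell$ to
the end and merges the result into $Q$.
\item \emph{Clean.} She deletes from $Q$ every echo with origin at most $s$, and
every record that is followed by a later record for the same address.
\item \emph{Place.} For $\ell=s,\ldots,0$, she moves into each bucket of level
$\ell$ the first $Z$ items of $Q$ whose paths contain that node, or all of them
if there are fewer. She then cuts $Q$ down to length $Z(2^\ell-1)+S$, and she
fails if this removes an item. What remains after level 0 is the new stash.
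\item \emph{Publish.} For $\ell=s,\ldots,0$, she draws a new $P_\ell$. In one
simultaneous scan of $B_\ell$, $P_\ell$, and $P_{\ell+1}$ (if $\ell<L$), she
writes out $r$ copies of each page and then $\Lambda_\ell$ empty cells, labeled
with their destinations from $P_\ell$. She permutes these to obtain $H_\ell$.
Finally she reads the root pointers from $P_0$.
\end{enumerate}
In Step~3, one scan of $Q$ selects the items for level $\ell$ and labels each
with its slot in $B_\ell$. These labels are increasing. Alice merges the
selected items with the list of all $Z2^\ell$ slots, copies each item into the
adjacent slot of the same name during a scan, and partitions to keep only the
slots. Thus level $\ell$ is filled at cost $O(|Q|+Z2^\ell)$.

When $s=L$, a new epoch begins. After Step~2 the list then consists of one
record for each address. Alice cuts it to length $n$, chooses a new hash
function, recomputes the tags, and resets the times to 0. She sorts the records
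by radix sort, using $O(\log n)$ calls to {\sc Partition}, and she continues
with Step~3. The first epoch is set up in the same way from the initial data.

After a failure, Alice reports an error, treats all lists as blank, and keeps to
the same schedule, reading only dummy cells.

\paragraph{Correctness and Analysis.}
We first show that the access phase has the information that it needs.

\begin{lemma}
\label{lem:correct}
Until a failure occurs, every request returns the correct value, and no cell of
a table $H_\ell$ is read twice between consecutive rebuilds of level $\ell$.
\end{lemma}
\begin{proof}
Every stored pointer is current. Indeed, a pointer to level $\ell$ is found only
among the root pointers, in pages of levels less than $\ell$, and in echoes with
origin less than $\ell$. All of these are replaced or deleted whenever level
$\ell$ is rebuilt. Also, the latest record of an address is never deleted.

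Consider request $\tau$. Let $A_\ell$ be the set of addresses whose paths
contain $v_\ell$ and that were requested after time $b_\ell$ and before time
$\tau$. We claim that, if iteration $\ell$ begins with done $=$ {\bf false},
then $F$ contains the pages of $v_0,\ldots,v_{\ell-1}$ and the set $A$ that
Alice computes is $A_\ell$. We use induction on $\tau$ and then on $\ell$.

Suppose that $F$ contains these pages. An item created after time $b_\ell$ has
taken part only in rebuilds with $s<\ell$. So if it still exists and its path
contains $v_\ell$, then it lies in the stash or in the bucket of one of
$v_0,\ldots,v_{\ell-1}$, and its fact is in $F$. This applies to the latest
record of each address in $A_\ell$, which gives $A_\ell\subseteq A$. The reverse
inclusion holds because a record with time greater than $b_\ell$ is created only
by a request at that time.

Next suppose that $x\notin A_\ell$. We show that $F$ contains the page of
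$v_\ell$ after iteration $\ell$. If $|A_\ell|<r$, then Alice reads it, using a
pointer from the page of $v_{\ell-1}$ or a root pointer. Otherwise, consider the
request at which the $r$th address joined $A_\ell$. That address had not been
requested since time $b_\ell$, and hence not since the latest rebuild of any
level $j\le\ell$. By induction, that request reached iteration $\ell$ with done
$=$ {\bf false} and $|A|=r-1$. It therefore created an echo with origin $\ell$
for every fact in the page of $v_\ell$. Level $\ell$ has not been rebuilt since,
so these echoes still exist, and their facts are in $F$ by the previous
paragraph. This proves the claim.

If done becomes {\bf true} at level $\ell$, then $x\in A_\ell$, and we have seen
that the latest record of $x$ is in $F$. Otherwise $F$ ends up containing every
record on the path of $x$ and in the stash. So the returned value is correct.

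Finally, a request that reads copy $|A_\ell|+1$ of $v_\ell$ adds $x$ to
$A_\ell$, so later requests use higher copy numbers. Each dummy position is
offered to only one request.
\end{proof}

The stash is the only possible cause of failure. We prove the following bound in
Appendix~\ref{app:stash}.

\begin{lemma}
\label{lem:stash}
Suppose that the simulation is run with an unlimited stash and without cutting
$Q$ in Step~3. For any fixed sequence of requests, the probability that the
stash holds more than $S$ items after a given access phase or rebuild phase is
$n^{-\Omega(\log\log n)}$.
\end{lemma}

The items left in $Q$ after level $\ell$ is filled must end up in the
$Z(2^\ell-1)$ slots of the levels above it or in the stash. So if the stash of
the unlimited execution never exceeds $S$, then no cut removes an item, and the
actual execution never fails.

We turn to obliviousness. Fix the requests and all the hash functions. Apart
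from the choice of cell to read, Alice's actions never depend on the position
stored in a pointer. Hence the movements of all items, the time of any failure,
and the indices $(v,i)$ or dummy numbers that she uses are now determined. They
do not depend on the permutations $P_\ell$.

The trace consists of probes at addresses fixed by the schedule, calls to the
operations of Lemma~\ref{lem:prim}, and the reads $H_\ell[p]$. By that lemma,
the traces of the calls have fixed distributions and are independent of one
another and of all the $P_\ell$. Between two rebuilds of level $\ell$, the cells
read from $H_\ell$ are the images under $P_\ell$ of a fixed sequence of distinct
indices. This follows from Lemma~\ref{lem:correct}, and it remains true after a
failure. These cells are therefore a uniformly random sequence of distinct
positions, independently for each rebuild and each level. So the distribution of
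the trace depends only on $n$ and the number of requests. By
Lemma~\ref{lem:hidden}, the same holds for each server's view.

It remains to count probes. An access phase makes
$O(rL)=O(\log n\log\log n)$ of them. In a rebuild, Steps 1--3 cost
$O(S+Z2^\ell)$ for each level $\ell\le s$. Step~4 handles $O(\rho2^\ell)$ cells
of $O(\rho)$ words for each such level. Level $\ell$ is rebuilt once every
$\rho2^\ell$ requests, so the amortized cost of rebuilding is
\[
\sum_{\ell=0}^{L}O\!\left(\frac{S+\rho^2 2^\ell}{\rho2^\ell}\right)
=O(S/\rho+\rho L)=O(\log n\log\log n).
\]
Starting an epoch costs an additional $O(n\log n)$ probes, once every
$\Lambda_L\ge n$ requests. The arrays occupy $O(\rho^22^L)=O(n\log\log n)$
words. The stash, the set $F$, and the hash function each occupy
$O(\log n\log\log n)$ words. We have proved the following.

\begin{theorem}
\label{thm:main}
A memory of $n$ words can be simulated obliviously on three servers with
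amortized overhead $O(\log n\log\log n)$, after a setup that makes $O(n\log n)$
probes. The simulation uses $O(\log n\log\log n)$ words of private memory and
$O(n\log\log n)$ words at the servers. On any sequence of $T$ requests, it
returns all the correct values except with probability
$T\cdot n^{-\Omega(\log\log n)}$.
\end{theorem}

The next two results are proved in Appendix~\ref{app:cor}. In both, the error
probability, and the statistical distance of each server's view from a fixed
distribution, are at most $T\cdot n^{-\Omega(\log\log n)}$.

\begin{corollary}
\label{cor:blocks}
A memory of $n$ blocks of $B\ge\log n$ bits can be simulated on three servers
with $O(B\log n+\log^2 n\log\log n)$ bits of amortized communication per
request, using $O(\log n\log\log n)$ blocks of private memory. For
$B=\Omega(\log n\log\log n)$, the overhead is $O(\log n)$.
\end{corollary}

\begin{corollary}
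\label{cor:const}
A memory of $n$ words can be simulated on three servers with $O(1)$ words of
private memory and expected amortized overhead $\log n\cdot(\log\log n)^{O(1)}$.
\end{corollary}

\section{Conclusion and Future Work}
We have shown that, with three servers, unconditional privacy costs at most a
$\log\log n$ factor more than privacy based on cryptography. The position map
does not have to be a separate recursive structure. It can be carried by the
tables that hold the data, provided that a shared stash covers for the nodes
that run out of copies.

Several questions remain open:
\begin{itemize}
\item
Can the overhead be reduced to $O(\log n)$ for word-sized blocks? Our extra
factor arises because an echo may pass through $\Theta(\log n)$ levels, so a
node must run out of copies with probability $O(1/\log n)$.
\item
Can the same bound be achieved with two servers, or with no probability of
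failure?
\item
Can it be achieved for every request, rather than in the amortized sense?
\end{itemize}

\begin{thebibliography}{99}
\small
\bibitem{ajtai} M.~Ajtai. Oblivious RAMs without cryptographic assumptions.
In {\it STOC}, 2010.
\bibitem{optorama} G.~Asharov, I.~Komargodski, W.-K.~Lin, K.~Nayak, E.~Peserico,
and E.~Shi. OptORAMa: Optimal oblivious RAM. {\it J.~ACM}, 70(1), 2023.
\bibitem{cknps} T.-H.~H.~Chan, J.~Katz, K.~Nayak, A.~Polychroniadou, and E.~Shi.
More is less: Perfectly secure oblivious algorithms in the multi-server setting.
In {\it ASIACRYPT}, 2018.
\bibitem{cns} T.-H.~H.~Chan, K.~Nayak, and E.~Shi. Perfectly secure oblivious
parallel RAM. In {\it TCC}, 2018.
\bibitem{cs} T.-H.~H.~Chan and E.~Shi. Circuit OPRAM: Unifying statistically and
computationally secure ORAMs and OPRAMs. In {\it TCC}, 2017.
\bibitem{csln} T.-H.~H.~Chan, E.~Shi, W.-K.~Lin, and K.~Nayak. Perfectly
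oblivious (parallel) RAM revisited, and improved constructions. In {\it ITC}, 2021.
\bibitem{cg} B.~Chazelle and L.~J.~Guibas. Fractional cascading: I.~A data
structuring technique. {\it Algorithmica}, 1, 1986.
\bibitem{dmn} I.~Damg\aa{}rd, S.~Meldgaard, and J.~B.~Nielsen. Perfectly secure
oblivious RAM without random oracles. In {\it TCC}, 2011.
\bibitem{go} O.~Goldreich and R.~Ostrovsky. Software protection and simulation
on oblivious RAMs. {\it J.~ACM}, 43(3), 1996.
\bibitem{gm} M.~T.~Goodrich and M.~Mitzenmacher. Privacy-preserving access of
outsourced data via oblivious RAM simulation. In {\it ICALP}, 2011.
arXiv:1007.1259.
\bibitem{gmot} M.~T.~Goodrich, M.~Mitzenmacher, O.~Ohrimenko, and R.~Tamassia.
Privacy-preserving group data access via stateless oblivious RAM simulation.
In {\it SODA}, 2012.
\bibitem{hamada} K.~Hamada, R.~Kikuchi, D.~Ikarashi, K.~Chida, and K.~Takahashi.
Practically efficient multi-party sorting protocols from comparison sort
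algorithms. In {\it ICISC}, 2012.
\bibitem{klo} E.~Kushilevitz, S.~Lu, and R.~Ostrovsky. On the (in)security of
hash-based oblivious RAM and a new balancing scheme. In {\it SODA}, 2012.
\bibitem{ln} K.~G.~Larsen and J.~B.~Nielsen. Yes, there is an oblivious RAM
lower bound! In {\it CRYPTO}, 2018.
\bibitem{lsy} K.~G.~Larsen, M.~Simkin, and K.~Yeo. Lower bounds for multi-server
oblivious RAMs. In {\it TCC}, 2020.
\bibitem{lwz} S.~Laur, J.~Willemson, and B.~Zhang. Round-efficient oblivious
database manipulation. In {\it ISC}, 2011.
\bibitem{lo} S.~Lu and R.~Ostrovsky. Distributed oblivious RAM for secure
two-party computation. In {\it TCC}, 2013.
\bibitem{meta} D.~Noble, B.~H.~Falk, and R.~Ostrovsky. MetaDORAM: Info-theoretic
distributed ORAM with less communication. IACR ePrint Archive, 2024.
\bibitem{os} R.~Ostrovsky and V.~Shoup. Private information storage.
In {\it STOC}, 1997.
\bibitem{ring} L.~Ren, C.~Fletcher, A.~Kwon, E.~Stefanov, E.~Shi, M.~van Dijk,
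and S.~Devadas. Constants count: Practical improvements to oblivious RAM.
In {\it USENIX Security}, 2015.
\bibitem{path} E.~Stefanov, M.~van Dijk, E.~Shi, T.-H.~H.~Chan, C.~Fletcher,
L.~Ren, X.~Yu, and S.~Devadas. Path ORAM: An extremely simple oblivious RAM
protocol. {\it J.~ACM}, 65(4), 2018.
\bibitem{ods} X.~S.~Wang, K.~Nayak, C.~Liu, T.-H.~H.~Chan, E.~Shi, E.~Stefanov,
and Y.~Huang. Oblivious data structures. In {\it CCS}, 2014.
\bibitem{wc} M.~N.~Wegman and J.~L.~Carter. New hash functions and their use in
authentication and set equality. {\it JCSS}, 22(3), 1981.
\end{thebibliography}

\appendix
\section{Proof of the Bound on the Stash}
\label{app:stash}

In this appendix we prove Lemma~\ref{lem:stash}. Fix the requests and a moment
just after an access phase or a rebuild phase. The only randomness that matters
is the hash function of the current epoch.

For $\ell<L$, let $W_\ell$ be the set of addresses named in the last
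$\Lambda_{\ell+1}$ requests of this epoch, or in all of them if there have been
fewer. Let $W_L$ be the set of all addresses. These sets are fixed, they are
nested, and $|W_\ell|\le2\rho2^\ell$.

The \emph{population} of a node $v$ at level $\ell$ is the set of addresses in
$W_\ell$ whose paths contain $v$. We write $\pop(v)$ for its size, and
$\pop(C)=\sum_{v\in C}\pop(v)$ for a set $C$ of nodes. An address is
\emph{attached} to $C$ if it is in the population of some node of $C$. Let
$\ex(C)$ be the number of nodes $v$, anywhere in the tree, such that
$\pop(v)\ge r$ and the population of $v$ contains an address attached to $C$.

We first reduce the problem to bounding $\pop(C)$ and $\ex(C)$ for small sets $C$.

\begin{lemma}
\label{lem:det}
Suppose that every connected set $C$ of nodes with $K\le|C|\le2K$ satisfies
$\pop(C)\le r|C|/4$ and $\ex(C)\le|C|/4$. Then the stash holds at most $S$ items.
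\end{lemma}
\begin{proof}
Consider the items now in the stash or in a bucket. The \emph{home level} of an
item is the largest $s$ such that levels $0,\ldots,s$ have been rebuilt together
since it was created, or 0 if there has been no rebuild. Records placed at the
start of the epoch have home level $L$. The \emph{home} of an item is the node
at its home level on its path. Let $\wt(C)$ be the number of items with homes
in $C$.

\emph{Bounding the weight.}
An item with home level $\lambda<L$ was created after time $b_{\lambda+1}$, and
hence by one of the last $\Lambda_{\lambda+1}$ requests. No item lies deeper
than its home. So two records for the same address cannot have the same home
level $\lambda\ge1$: both would have been gathered at time $b_\lambda$, and the
older one deleted. It follows that at most $\pop(v)$ records have a given
non-root node $v$ as home. At most $\Lambda_1=2\rho$ records have the root as
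home.

Now take an echo with home in $C$. It was created when a request for some
address $x$ read the last copy of a node $v$, say at level $\ell$. The echo has
the tag of $x$, so $x$ is in the population of the echo's home and is attached
to $C$. The echo still exists, so level $\ell$ has not been rebuilt since.
Therefore $x$ and $r-1$ other addresses whose paths contain $v$ have been
requested after time $b_\ell$, and $v$ is counted by $\ex(C)$. The last copy of
$v$ is read at most once between rebuilds, and this creates at most $Z+2r=4r$
echoes. So for every $C$ as in the hypothesis,
\[
\wt(C)\le\pop(C)+2\rho+4r\cdot\ex(C)\le\frac{r|C|}{4}+2\rho+r|C|\le Z|C|.
\]

\emph{From weights to the stash.}
We use the following invariant. On the path of any item, every non-root node
that is deeper than the item's location and no deeper than its home has a full
bucket. Here the stash is regarded as lying above the root. The invariant is
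trivial for a new item. A rebuild of levels $0,\ldots,s$ preserves it, because
placement is greedy at those levels and the deeper buckets do not change.

Let $\mathcal T$ be the largest connected set of nodes that contains the root
and in which every non-root node has a full bucket. By the invariant, every item
in the stash or in a bucket of $\mathcal T$ has its home in $\mathcal T$. So the
stash holds at most $\wt(\mathcal T)-Z(|\mathcal T|-1)$ items.

Repeatedly cut from $\mathcal T$ a minimal subtree with at least $K$ nodes. Each
piece is connected and has fewer than $2K$ nodes, so its weight is at most $Z$
times its size. What is left has fewer than $K$ nodes. It is contained in some
connected set of $K$ nodes, so its weight is at most $ZK$. Thus
$\wt(\mathcal T)\le Z|\mathcal T|+ZK$, and the stash holds at most $Z(K+1)=S$
items.
\end{proof}

One address may belong to the populations of many nested nodes. The next lemma
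shows that this does not spoil the tail bound, because each further level halves
the probability that the address stays on a given path.

\begin{lemma}
\label{lem:pop}
Let $V$ be a fixed set of $z$ nodes, with $1\le z\le2K$, and let $X$ be a fixed
set of at most $z$ addresses. Condition on the tags of $X$. The probability that
the addresses outside $X$ contribute at least $rz/4$ to $\pop(V)$ is at most
$2^{-11\rho z}$.
\end{lemma}
\begin{proof}
Let $t=rz/4=50\rho z$. Since $z+t\le rK$, the tags outside $X$ are still
$t$-wise independent. For $x\notin X$, let $Y_x$ be the contribution of $x$ to
$\pop(V)$. Put $\theta=3/2$, and let $g_x=\theta^{Y_x}$ if $Y_x>0$ and $g_x=0$
otherwise. If $\sum_xY_x\ge t$, then some set $J$ of at most $t$ addresses has
$\prod_{x\in J}g_x\ge\theta^t$. By Markov's inequality and $t$-wise
independence,
\[
\Pr\Big(\sum_xY_x\ge t\Big)
\le\theta^{-t}\sum_{|J|\le t}\ \prod_{x\in J}\E[g_x]
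\le\theta^{-t}\exp\Big(\sum_x\E[g_x]\Big).
\]
Let $a(x)$ be the least $a$ with $x\in W_a$. If the deepest node of $V$ whose
population contains $x$ is at level $\ell$, then $Y_x\le\ell-a(x)+1$. Charge
$g_x$ to that node. The expected total charge to a node at level $\ell$ is at
most
\[
\sum_{a=0}^{\ell}|W_a|\,2^{-\ell}\,\theta^{\ell-a+1}
\le2\rho\,\theta\sum_{j\ge0}(\theta/2)^j=12\rho.
\]
So the probability is at most $(2/3)^{50\rho z}e^{12\rho z}\le2^{-11\rho z}$.
\end{proof}

The nodes counted by $\ex(C)$ are not fixed in advance, so we cannot apply
Lemma~\ref{lem:pop} to them directly. We first separate the addresses that
identify these nodes from the addresses that fill them.

\begin{lemma}
\label{lem:ex}
For any fixed set $C$ of $c$ nodes, with $K\le c\le2K$, we have
$\Pr(\ex(C)>c/4)\le2^{-\rho c/4}$.
\end{lemma}
\begin{proof}
Let $z=\lceil c/32\rceil$. Consider an outcome in which $\ex(C)>c/4$. For each
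node $v$ counted by $\ex(C)$, choose an address $x_v$ in its population that is
attached to $C$, and choose $r-1$ other addresses in its population.

Form a random pool that contains each address independently with probability
$1/4$. Say that $v$ is \emph{kept} if $x_v$ is in the pool and at least $r/4$ of
the $r-1$ other addresses are not. By Markov's inequality, the second condition
holds with probability at least $1/2$, so $v$ is kept with probability at least
$1/8$. Hence some pool keeps at least $z$ nodes. Let $V$ consist of $z$ of them,
and let $X=\{x_v:v\in V\}$. Then
\begin{enumerate}
\item $|X|\le z$, and every address in $X$ is attached to $C$;
\item every node of $V$ lies on the path of an address in $X$;
\item the addresses outside $X$ contribute at least $rz/4$ to $\pop(V)$.
\end{enumerate}

We bound the probability that such $X$ and $V$ exist. Let $p_x$ be the
probability that $x$ is attached to $C$. Each node has expected population at
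most $2\rho$, so $\sum_xp_x\le2\rho c\le64\rho z$. The expected number of sets
$X$ that satisfy the first condition is therefore at most
\[
\sum_{j=0}^{z}\frac{(64\rho z)^j}{j!}\le(64e\rho)^z.
\]
Given $X$ and its tags, at most $\binom{z(L+1)}{z}\le(e(L+1))^z$ sets $V$
satisfy the second condition. By Lemma~\ref{lem:pop}, each of them satisfies the
third with conditional probability at most $2^{-11\rho z}$. Since
$L+1\le2\cdot2^\rho$, for large $n$ the total is at most
\[
\big(64e^2\rho\,(L+1)\,2^{-11\rho}\big)^z\le2^{-9\rho z}\le2^{-\rho c/4}.
\]
\end{proof}

We can now prove Lemma~\ref{lem:stash}. The tree has at most $2^{L+1}4^c$
connected sets of $c$ nodes. Apply Lemma~\ref{lem:pop} (with $X$ empty) and
Lemma~\ref{lem:ex} to each set with $K\le c\le2K$. The hypothesis of
Lemma~\ref{lem:det} fails with probability at most
\[
2^{L+1}\sum_{c=K}^{2K}4^c\big(2^{-11\rho c}+2^{-\rho c/4}\big)
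=n^{-\Omega(\log\log n)}.
\]

\section{Proofs of the Corollaries}
\label{app:cor}

\paragraph{Larger blocks.}
We use the following result on Path ORAM~\cite{path}, with buckets of capacity 5
and a tree of height $\lceil\log n\rceil$. Each request reads and replaces one
$O(\log n)$-bit entry of a position map. It also reads and rewrites one
root-to-leaf path, and these paths are independent and uniform. The probability
that more than $R$ blocks remain in the stash after a given request is at most
$14\cdot(0.6002)^R$.

Store the tree in the hidden memory of Lemma~\ref{lem:hidden}, take
$R=\Theta(\log n\log\log n)$, and simulate the position map using
Theorem~\ref{thm:main}. The path costs $O(B\log n)$ bits per request, and the
position map costs $O(\log^2n\log\log n)$ bits. This proves
Corollary~\ref{cor:blocks}.

\paragraph{Constant private memory.}
Chan, Nayak, and Shi~\cite{cns} simulate a memory of $M$ words using $O(1)$
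private words, with no error and with expected amortized overhead $O(\log^3M)$.
The distribution of their address sequence depends only on $M$ and the number of
operations. We run their simulation in the hidden memory, to hold the
$M=O(\log n\log\log n)$ words that Alice keeps privately in
Theorem~\ref{thm:main}. It suffices to show that she needs only
$O(\log n(\log\log n)^2)$ amortized operations on these words per request, on a
fixed schedule.

Computing a tag takes $O(rK)$ operations, and she computes $O(1)$ tags per
request in the amortized sense. In an access phase, she keeps the
$O(\log n\log\log n)$ facts of $F$ in a balanced search tree, which also gives
the latest known record of each address. The levels $\ell$ at which an address
belongs to $A$ form an interval, determined by the time of this record and by
the common prefix of its tag with the tag of $x$. She maintains the endpoints of
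these intervals in a balanced tree of counters, from which she can read $|A|$ at
any level. Each fact and each level therefore costs $O(\log\log n)$ operations.

In a rebuild, sorting the stash takes $O(S\log S)$ operations. All other work
takes $O(1)$ operations per probe. She pads each of these steps to its
worst-case length, so the number of operations between consecutive probes is
independent of her data and requests. The resulting overhead is
$O(\log n(\log\log n)^5)$, which proves Corollary~\ref{cor:const}.

\end{document}
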